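\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\def\ep{\varepsilon}
\newcommand{\bb}{{\bf b}}
\newcommand{\ww}{{\bf w}}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{\large\bf The Harnack inequality for equations with a drift\\
of nonpositive divergence: the whole Morrey scale\\ and a converse theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The Harnack inequality, with the H\"older estimate and the Liouville theorem that follow from it, is a
central fact in the theory of second order equations with rough coefficients. This paper asks which
lower-order coefficients it tolerates.\medskip

The equations under study are
$${\cal L}u\equiv-D_i\big(a_{ij}(x)D_ju\big)+b_i(x)D_iu=0,\eqno({\bf DE})$$
$${\cal M}u\equiv\partial_tu-D_i\big(a_{ij}(x;t)D_ju\big)+b_i(x;t)D_iu=0,\eqno({\bf DP})$$
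where $x\in\R^n$, $n\ge2$. Throughout the paper the $a_{ij}$ are measurable,
\begin{equation}\label{ell}
a_{ij}\xi_i\xi_j\ge\nu|\xi|^2,\qquad |a_{ij}\xi_i\eta_j|\le\nu^{-1}|\xi||\eta|,\qquad \xi,\eta\in\R^n,
\end{equation}
and the drift $\bb=(b_i)$ is locally integrable and satisfies, as a distribution,
\begin{equation}\label{sign}
\dv\bb\le0.
\end{equation}
As in \cite{NU}, we prove {\it a priori} estimates for Lipschitz generalized (sub/super)solutions.
If $\bb$ is bounded, the proofs apply equally to continuous weak (sub/super)solutions of finite energy.
This includes all weak solutions, since they are continuous \cite{LSU}. No constant will depend on
$\sup|\bb|$ or on the Lipschitz norm of $u$.\medskip

For $\bb\equiv0$ the theory is due to E.~De Giorgi \cite{DG}, J.~Nash \cite{Na} and J.~Moser \cite{Mo}.
Under (\ref{sign}), A.I.~Nazarov and N.N.~Ural'tseva \cite[Theorem 3.7]{NU} proved the Harnack inequality for
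({\bf DP}) with $\bb$ in the scale-invariant Morrey space $\mathbb M^\alpha_{q,\ell}$,
$\alpha=\frac nq+\frac2\ell-1$, provided that $0\le\alpha<1$. For ({\bf DE}) their range is
$\frac n2<q\le n$. D.~Albritton and H.~Dong \cite{AD} showed that the restriction $\alpha<1$ is sharp for the local
maximum estimate if only the Lebesgue norm $\|\bb\|_{q,\ell}$ is controlled.

Another line of work goes back to H.~Osada \cite{Os}. For divergence-free $\bb\in L_\infty(BMO^{-1})$,
H\"older continuity was proved by S.~Friedlander and V.~Vicol \cite{FV}, the Harnack inequality by G.~Seregin,
L.~Silvestre, V.~\v Sver\'ak and A.~Zlato\v s \cite{SSSZ}, and Gaussian bounds by Z.~Qian and G.~Xi \cite{QX}.
Continuing \cite{Se}, D.~Kinzebulatov and Yu.A.~Sem\"enov \cite{KS} considered the wider class
\begin{equation}\label{KS}
\Big|\int\bb(x;t)\psi^2(x)\,dx\Big|\le\delta\|D\psi\|_2\|\psi\|_2+g(t)\|\psi\|_2^2,\qquad
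\int_s^tg\le c\sqrt{t-s}.
\end{equation}
They obtained the upper Gaussian bound in this class, and the lower bound and H\"older continuity in a
subclass. For elliptic equations see \cite{KV}. The last two papers also allow $\dv\bb$ to have a small
positive part, which we do not.\medskip

We prove two main results. The first one (Theorem 2.6) removes the restriction $\alpha<1$ altogether:
{\it the Harnack inequality holds for $\bb\in\mathbb M^\alpha_{q,\ell}$ with any $q,\ell\in[1,\infty]$}.
Thus it suffices that
$$\int_{Q_r(z)}|\bb|\,dxdt\le Kr^{n+1}$$
for all parabolic cylinders $Q_r(z)$, with any finite $K$. Every translation- and scale-invariant norm that
controls the local $L_1$ norm implies this condition. In fact we need less. Denote by $[\bb]_Q$ the least
$K$ such that
\begin{equation}\label{B}
\Big|\int\bb\cdot\ww\,dxdt\Big|\le K\big(r^{n+1}\|\ww\|_\infty+r^{\frac{n+2}2}\|D\ww\|_2\big)
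\end{equation}
whenever $Q_r(z)\subset Q$ and $\ww$ is a bounded field with $D\ww\in L_2(\R^{n+1})$ that vanishes outside
$Q_r(z)$. The Harnack constant depends only on $n$, $\nu$ and $[\bb]_Q$. This also covers
$L_\infty(BMO^{-1})$ and the whole class (\ref{KS}).

The second result (Theorem 4.6) is a converse: {\it for time-independent coefficients, the parabolic Harnack
inequality holds on all scales if and only if $\bb\in BMO^{-1}$}. The same condition is equivalent to the H\"older
estimate, to the upper Gaussian bound, and to a diffusive bound for the mean square displacement.
V.G.~Maz'ya and I.E.~Verbitsky \cite{MV} proved that, for a divergence-free drift, $\bb\in BMO^{-1}$ is
equivalent to the boundedness of the bilinear form of $\cal L$. As far as we know, its necessity for the Harnack
inequality is new even for $a_{ij}=\delta_{ij}$ and $\dv\bb=0$. For time-dependent drifts condition (\ref{B})
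is not necessary (Remark 5), and we do not claim a characterization.

The restriction $\alpha<1$ arises when the drift term is estimated by an embedding theorem valid for all
functions. We estimate it only for subsolutions. We cover their level sets by cylinders, in the spirit of the
boxing inequality (see \cite{MZ}), and run De Giorgi's iteration on the sum $\sum r_k^{n+1}$ of powers of the
radii. The converse rests on the $T(b)$ argument from the solution of the Kato problem \cite{HLM},
\cite{AHLMT}. That argument was extended to operators with a $BMO$ antisymmetric part in \cite{EH}. Here we run
it with no information on the size of $\bb$.\medskip

Section 2 treats parabolic equations, and Section 3 draws the consequences for elliptic ones. Section 4 contains
the bounds for the fundamental solution and the converse theorem.\medskip

We use the following notation. For $z=(x;t)$ we put
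$$Q_R(z)=B_R(x)\times\,]t-R^2,t[,$$
$$Q_R^-(z)=B_R(x)\times\,]t-R^2,t-\tfrac14R^2[,\qquad Q_R^+(z)=B_R(x)\times\,]t-\tfrac14R^2,t[,$$
and we omit $z$ if it is the origin. $D$ is the gradient in $x$, repeated indices $i,j$ are summed, $|E|$ is the
Lebesgue measure of $E$, and $f_+=\max\{f,0\}$. The norm in $L_p$ is $\|\cdot\|_p$, and $\|\cdot\|_{q,\ell}$ is the
$L_\ell$ norm in $t$ of the $L_q$ norm in $x$. The Morrey norms are
$$\|f\|_{\mathbb M^\alpha_{q,\ell}(Q)}=\sup_{Q_r(z)\subset Q}r^{-\alpha}\|f\|_{q,\ell,Q_r(z)},\qquad
\|f\|_{\mathbb M^\alpha_q(\Omega)}=\sup_{B_r(x)\subset\Omega}r^{-\alpha}\|f\|_{q,B_r(x)}.$$
The letters $C$, $c$, $N$ stand for positive constants.

\section{Parabolic case}

The quantity $[\bb]_Q$ is invariant under translations and under the scaling
$\bb\to\lambda\bb(\lambda x;\lambda^2t)$, so we normalize cylinders freely. Unless otherwise indicated, $C$ and $c$
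depend only on $n$ and $\nu$ in this section.

Let $u$ be a subsolution of ${\cal M}u=0$. Let $\varphi\ge0$ be a nondecreasing function with Lipschitz
derivative on the range of $u$, not necessarily convex, and put $h=\varphi(u)$. Let $\xi\ge0$ be a smooth function
vanishing near the lateral surface. We use the test function $\varphi'(u)\xi$ and note that
$\iint b_iD_i(h\xi)\ge0$ by (\ref{sign}). This gives
\begin{multline}\label{basic}
\int h\xi\,dx\Big|_{t_1}^{t_2}+\int_{t_1}^{t_2}\!\!\int\big(\varphi''(u)a_{ij}D_juD_iu\,\xi
+a_{ij}D_jhD_i\xi-h\,\partial_t\xi\big)\,dxdt\\
\le\int_{t_1}^{t_2}\!\!\int h\,b_iD_i\xi\,dxdt.
\end{multline}

A finite family $\{Q_{r_k}(z^k)\}$ is called a {\it covering of $S$ within $Q$} if the closures of these
cylinders cover $S$ and $Q_{2r_k}(z^k)\subset Q$ for all $k$.\medskip

{\bf Lemma 2.1}. {\it Let $\ww$ be a bounded field with $D\ww\in L_2$ that vanishes outside $S$, and let
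$\{Q_{r_k}(z^k)\}$ be a covering of $S$ within $Q$. Then}
$$\Big|\int\bb\cdot\ww\,dxdt\Big|\le C(n)[\bb]_Q\Big(\|\ww\|_\infty\sum_kr_k^{n+1}
+\|D\ww\|_2\Big(\sum_kr_k^{n+2}\Big)^{\frac12}\Big).$$

\begin{proof} We use a partition of unity of Harvey--Polking type \cite{HP}. Let $r_1\ge r_2\ge\dots$, and put
$\chi_k=\min\{1,(2-|x-x^k|/r_k)_+\}$ for $t^k-r_k^2<t<t^k$ and $\chi_k=0$ otherwise. Set
$$\phi_1=\chi_1,\qquad\phi_k=\max_{l\le k}\chi_l-\max_{l<k}\chi_l.$$
Then $0\le\phi_k\le\chi_k$ and $|D\phi_k|\le2/r_k$. Also $\sum\phi_k\le1$, with equality a.e.\ on $S$.
By (\ref{B}) in $Q_{2r_k}(z^k)$,
$$\Big|\int\bb\cdot\phi_k\ww\Big|\le C(n)[\bb]_Q\big(r_k^{n+1}\|\ww\|_\infty
+r_k^{\frac{n+2}2}\|\phi_kD\ww\|_2\big).$$
We sum over $k$ and use the Cauchy inequality together with $\sum\phi_k^2\le1$.
\end{proof}

We first work under a smallness condition. It is essential that its threshold does not depend on $\nu$, since this
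will allow us to remove it. The next statement is an intermediate value lemma of De Giorgi type, cf.\ \cite{CV}.
It requires no upper bound for $u$.\medskip

{\bf Lemma 2.2}. {\it There exists $\ep_0=\ep_0(n)>0$ with the following property. Let
$[\bb]_{Q_{2R}}\le\ep_0$, and let $u$ be a subsolution of ${\cal M}u=0$ in $Q_{2R}$. If $k<l$, $\delta>0$ and}
$$|\{u\le k\}\cap Q_R^-|\ge\delta R^{n+2},\qquad|\{u\ge l\}\cap Q_R^+|\ge\delta R^{n+2},$$
{\it then}
$$\int_{Q_{2R}}|D(u-k)_+|^2\,dxdt\ge c(n,\nu,\delta)\,(l-k)^2R^n.$$

\begin{proof} Let $R=1$, $k=0$, $l=1$. Denote the integral by $E$; we may assume $E\le1$. Fix a smooth
nondecreasing $\varphi$ that equals $0$ on $]-\infty,0]$ and $1$ on $[1,\infty[$. Fix also a nonnegative
$\xi\in{\cal C}_0^\infty(B_2)$ with $\int\xi=1$. Put $h=\varphi(u)$ and $m(t)=\int h\xi\,dx$.

The Poincar\'e inequality gives $\int_{Q_2}|h-m(t)|^2\le CE$. Hence there are $t_1<-\frac14<t_2$ with
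$m(t_1)^2\le CE/\delta$ and $(1-m(t_2))^2\le CE/\delta$. On the other hand, $\|hD\xi\|_\infty$ and
$\|D(hD\xi)\|_{2,Q_2}$ are bounded by a constant depending only on $n$. So (\ref{basic}) and (\ref{B}) give
$$m(t_2)-m(t_1)\le C(E+\sqrt E)+C_0(n)\ep_0.$$
With $\ep_0=(2C_0)^{-1}$ we obtain $\frac12\le C(1+\delta^{-\frac12})\sqrt E$.
\end{proof}

The following lemma is the main step.\medskip

{\bf Lemma 2.3}. {\it Let $[\bb]_{Q_{2R}}\le\ep_0$. There exists $\mu=\mu(n,\nu)>0$ such that any subsolution
$u\le1$ of ${\cal M}u=0$ in $Q_{2R}$ with $|\{u>0\}\cap Q_{2R}|\le\mu R^{n+2}$ satisfies $u\le\frac12$ in
$Q_{R/2}$.}

\begin{proof} Let $R=1$. For $m\ge0$ put
$$R_m=\tfrac12(1+2^{-m}),\qquad k_m=\tfrac12(1-2^{-m}),\qquad S_m=\{u>k_m\}\cap Q_{R_m}.$$
We construct coverings of $S_m$ within $Q_2$ by induction, and denote by $Z_m$ the corresponding sum
$\sum r_k^{n+1}$. The set $S_0$ is covered by $Q_1$, so $Z_0=1$. All radii are at most $1$, and therefore
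\begin{equation}\label{SZ}
|S_m|\le C\sum r_k^{n+2}\le CZ_m.
\end{equation}

{\bf 1}. Put $v=(u-k_m)_+$ and $R'=\frac12(R_m+R_{m+1})$. Let $\zeta$ be a cut-off function that equals $1$ in
$Q_{R'}$, vanishes near the parabolic boundary of $Q_{R_m}$, and satisfies
$|D\zeta|^2+|D^2\zeta|+|\partial_t\zeta|\le C4^m$. We take $h=v^2$ and $\xi=\zeta^2$ in (\ref{basic}). The field
$\ww=2v^2\zeta D\zeta$ vanishes outside $S_m$, and
$$\|\ww\|_\infty\le C2^m,\qquad\|D\ww\|_2\le C2^m\|\zeta Dv\|_2+C4^m|S_m|^{\frac12}.$$
Lemma 2.1 and (\ref{SZ}) yield $\|\zeta Dv\|_2^2\le C2^mZ_m^{1/2}\|\zeta Dv\|_2+C4^mZ_m$. Thus
\begin{equation}\label{energy}
\int_{Q_{R'}}|Dv|^2\,dxdt\le C4^mZ_m.
\end{equation}

{\bf 2}. For $j\ge0$ put
$$\rho_j=2^{-m-4-j},\qquad l_j=k_m+2^{-m-3}(1-2^{-j/4}).$$
Then $l_{j+1}-l_j\ge c\,2^{-m}\rho_j^{1/4}$ and $l_j<k_{m+1}-2^{-m-3}$. Moreover,
$Q_{2\rho_0}(z)\subset Q_{R'}$ for $z\in S_{m+1}$. Assume that
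\begin{equation}\label{start}
|S_m|\le\tfrac12|Q_{\rho_0}|.
\end{equation}
We call an index $j$ {\it heavy} for $z\in S_{m+1}$ if
$$|\{u>l_j\}\cap Q_{\rho_j}(z)|>\tfrac12|Q_{\rho_j}|.$$
By (\ref{start}), the index $0$ is not heavy. By uniform continuity of $u$, some index $J$ is heavy for all
$z\in S_{m+1}$. Hence for each $z$ there is $j<J$ such that $j$ is not heavy and $j+1$ is heavy. Put
$\rho=\rho(z)=\rho_j$. Since $|Q_\rho^+|=\frac14|Q_\rho|$ and $Q_{\rho/2}(z)\subset Q_\rho^+(z)$, we have
$$|\{u\le l_j\}\cap Q_\rho^-(z)|\ge\tfrac14|Q_\rho|,\qquad
|\{u>l_{j+1}\}\cap Q_\rho^+(z)|\ge\tfrac12|Q_{\rho/2}|.$$
The second set lies in $S_m$. From this and Lemma 2.2 we get
\begin{equation}\label{stop}
\rho^{n+2}\le C|S_m|,\qquad\rho^{n+\frac12}\le C4^m\int_{Q_{2\rho}(z)}|Dv|^2\,dxdt.
\end{equation}

The function $\rho(z)$ takes finitely many values. Selecting cylinders in the order of decreasing radii, we find a
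finite disjoint family $Q_{2\rho(z^k)}(z^k)$ such that every $Q_{2\rho(z)}(z)$ meets a member of the family whose
radius is not smaller. Put $r_k=4\rho(z^k)\le\frac14$. The cylinders
$Q_{r_k}\big(x^k;\min\{0,t^k+\frac14r_k^2\}\big)$ then form a covering of $S_{m+1}$ within $Q_2$. By
disjointness, (\ref{stop}) and (\ref{energy}),
\begin{equation}\label{rec}
Z_{m+1}\le\max_kr_k^{\frac12}\sum_kr_k^{n+\frac12}\le C\,16^m|S_m|^\sigma Z_m,\qquad\sigma=\frac1{2n+4}.
\end{equation}

{\bf 3}. Put $A=16^{2/\sigma}$ and suppose that $Z_m\le A^{-m}$. Then
$$|S_m|\le\min\{\mu,CA^{-m}\}\le(C\mu)^{\frac12}A^{-\frac m2}.$$
If $\mu=\mu(n,\nu)$ is small enough, this implies (\ref{start}), and (\ref{rec}) gives
$Z_{m+1}\le C\mu^{\sigma/2}Z_m\le A^{-m-1}$. So the induction goes through, and $|S_m|\to0$.
\end{proof}

{\bf Corollary 2.1}. {\it Let $[\bb]_{Q_R}\le\ep_0$, and let $u\le1$ be a subsolution of ${\cal M}u=0$ in $Q_R$
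with $u(0;0)\ge\eta>0$. Then $|\{u>0\}\cap Q_R|\ge c(n,\nu,\eta)R^{n+2}$.}

\begin{proof} Otherwise we could apply Lemma 2.3 successively to $u,2u,4u,\dots$ in
$Q_R,Q_{R/4},Q_{R/16},\dots$ until we reach $u(0;0)<\eta$.
\end{proof}

{\bf Lemma 2.4}. {\it Let $[\bb]_{Q_{3R}}\le\ep_0$, and let $V\ge0$ be a supersolution of ${\cal M}V=0$ in
$Q_{3R}$. If $|\{V\ge k\}\cap Q_R^-|\ge\delta R^{n+2}$ for some $k,\delta>0$, then $V\ge\beta k$ in $Q_{R/8}$,
where $\beta=\beta(n,\nu,\delta)\in\,]0,1[$.}

\begin{proof} Let $R=k=1$. We use a variant of Moser's logarithmic substitution. For $s\ge3$ put
$$\psi(\tau)=\frac1s\ln\Big(1+\frac1{\tau+(e^s-1)^{-1}}\Big),\qquad\tau\ge0.$$
This function is positive and decreasing, $\psi(0)=1$, $\psi(1)\le\frac14$, and $\psi''\ge s\psi'^2$. Hence
$h=\psi(V)$ is a subsolution with values in $]0,1]$.

We apply (\ref{basic}) with $u=-V$, $\varphi(\tau)=\psi(-\tau)$ and $\xi=\zeta^2$, where $\zeta$ is a cut-off
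function in $Q_3$ that equals $1$ in $Q_2$. Together with (\ref{B}), this gives
$s\|\zeta Dh\|_2^2\le C(1+\|\zeta Dh\|_2)$. Therefore $\int_{Q_2}|Dh|^2\le C/s$.

We know that $|\{h\le\frac14\}\cap Q_1^-|\ge\delta$. So, if $s=s(n,\nu,\delta)$ is large, Lemma 2.2 forces
$|\{h\ge\frac12\}\cap Q_1^+|<4^{-n-2}\mu$. Lemma 2.3, applied to $2h-1$ in $Q_{1/2}\subset Q_1^+$, shows that
$h\le\frac34$ in $Q_{1/8}$. Thus we can take $\beta=\psi^{-1}(\frac34)$.
\end{proof}

{\bf Lemma 2.5}. {\it Let $[\bb]_{Q_{24R}(z)}\le\ep_0$, $z=(x;t)$. Then any nonnegative solution of
${\cal M}u=0$ in $Q_{24R}(z)$ satisfies}
$$u(x;t-32R^2)\le N_1(n,\nu)\inf_{Q_R(z)}u.$$

\begin{proof} We use the maximum point argument of M.V.~Safonov \cite{Sa}, as is done in \cite{NU}. Let $R=1$,
$z=(0;32)$ and $u(0;0)>0$. Let $2^{-\gamma}$ be the constant $\beta$ of Lemma 2.4 for $\delta=|Q_{1/16}|$. Put
$d(x;t)=\min\{1-|x|,\sqrt{1+t}\}$, and let $z^*=(y;s)$ be a maximum point of $d^\gamma u$ in $\overline Q_1$. Set
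$\rho=\frac12d(z^*)$ and $k=\frac12u(z^*)$.

In $Q_\rho(z^*)$ we have $d\ge\rho$, and so $u\le2^{\gamma+1}k$. Corollary 2.1, applied to
$(u-k)/(2^{\gamma+1}k)$, gives $|\{u>k\}\cap Q_\rho(z^*)|\ge c\rho^{n+2}$.

Put $R_j=2^{j+1}\rho$ and $z^j=(y;s+\frac12R_j^2)$ for $0\le j\le J$, where $\frac12<R_J\le1$. Then
$$Q_\rho(z^*)\subset Q^-_{R_0}(z^0),\quad Q_{R_j/8}(z^j)\subset Q^-_{R_{j+1}}(z^{j+1}),\quad
Q_{R_J/8}(z^J)\subset Q_8^-(z),$$
and all $Q_{3R_j}(z^j)$ lie in $Q_{24}(z)$. Applying Lemma 2.4 along this chain, we obtain
$$\inf_{Q_1(z)}u\ge c\,2^{-\gamma J}k\ge c\,(2\rho)^\gamma k=\tfrac c2\,d(z^*)^\gamma u(z^*)
\ge\tfrac c2\,u(0;0).\qedhere$$
\end{proof}

{\bf Theorem 2.6} (the Harnack inequality). {\it Let $\cal M$ be an operator of the form (\,{\bf DP}) in $Q_{2R}$
satisfying (\ref{ell}) and (\ref{sign}), and let $[\bb]_{Q_{2R}}\le K<\infty$. Then any nonnegative Lipschitz
solution of ${\cal M}u=0$ in $Q_{2R}$ satisfies}
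\begin{equation}\label{Harnack}
\sup_{Q_R(0;-2R^2)}u\le N\inf_{Q_R}u,
\end{equation}
{\it where $N$ depends only on $n$, $\nu$ and $K$. In particular, for arbitrary $q,\ell\in[1,\infty]$ and
$\alpha=\frac nq+\frac2\ell-1$, inequality (\ref{Harnack}) holds with $N$ depending only on $n$, $\nu$ and
$\|\bb\|_{\mathbb M^\alpha_{q,\ell}(Q_{2R})}$.}

\begin{proof} Let $R=1$ and $0<\theta\le\frac1{36}$. The function $u^\theta(x;t)=u(x;\theta t)$ solves the equation
with coefficients $\theta a_{ij}(x;\theta t)$ and $\bb^\theta=\theta\bb(x;\theta t)$. Condition (\ref{ell}) holds for
it with $\theta\nu$ in place of $\nu$. We claim that
\begin{equation}\label{small}
[\bb^\theta]_{Q'}\le C(n)K\sqrt\theta,\qquad Q'=B_{3/2}\times\,]-\tfrac7{2\theta},0[.
\end{equation}
Indeed, let $\ww$ be a test field in $Q_r(x^0;t^0)\subset Q'$. The field
$\widetilde\ww(x;t)=\ww(x;t/\theta)$ vanishes outside $B_r(x^0)\times\,]\theta t^0-\theta r^2,\theta t^0[$. This set
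has a covering within $Q_2$ by at most $C(n)\theta^{-n/2}$ cylinders of radius $r\sqrt\theta$. By Lemma 2.1,
$$\Big|\int\bb^\theta\cdot\ww\Big|=\Big|\int\bb\cdot\widetilde\ww\Big|
\le C(n)K\big(\sqrt\theta\,r^{n+1}\|\ww\|_\infty+\theta\,r^{\frac{n+2}2}\|D\ww\|_2\big),$$
and (\ref{small}) follows. We fix $\theta=\theta(n,K)$ so that $[\bb^\theta]_{Q'}\le\ep_0(n)$.

Let $x,y\in B_1$ and $-\frac3\theta<s<-\frac2\theta$, $-\frac1\theta<t<0$. Divide the segment from $(y;s)$ to
$(x;t)$ into $m$ equal parts, and define $r$ by $32mr^2=t-s$. Then $\frac1m\le r^2\le\frac1{m\theta}$. So for a
large $m=m(\theta)$ we have $\frac2m\le r\le\frac1{48}$. Lemma 2.5 applies to each part, within $Q'$, and gives
$u^\theta(y;s)\le N_1(n,\theta\nu)^mu^\theta(x;t)$. This is (\ref{Harnack}).

Finally, the H\"older inequality gives
$[\bb]_Q\le\|\bb\|_{\mathbb M^{n+1}_{1,1}(Q)}\le C(n)\|\bb\|_{\mathbb M^\alpha_{q,\ell}(Q)}$.
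\end{proof}

{\bf Corollary 2.2} (H\"older estimate). {\it If $[\bb]_{Q_R}\le K$, then any Lipschitz solution of ${\cal M}u=0$ in
$Q_R$ satisfies}
\begin{equation}\label{Holder}
\osc_{Q_\rho}u\le N_2\Big(\frac\rho R\Big)^\gamma\osc_{Q_R}u,\qquad0<\rho\le R,
\end{equation}
{\it where $N_2$ and $\gamma>0$ depend only on $n$, $\nu$ and $K$.}

\begin{proof} We add the inequalities (\ref{Harnack}) for $u-\inf_{Q_{2r}}u$ and $\sup_{Q_{2r}}u-u$. This gives
$\osc_{Q_r}u\le(1-N^{-1})\osc_{Q_{2r}}u$, and we iterate.
\end{proof}

{\bf Corollary 2.3} (the Liouville theorem). {\it If $[\bb]_{\R^n\times\R_-}<\infty$, then every bounded, locally
Lipschitz solution of ${\cal M}u=0$ in $\R^n\times\R_-$ is constant.}

\begin{proof} Let $R\to\infty$ in (\ref{Holder}).
\end{proof}

{\bf Remark 1}. The quantity $[\bb]_Q$ is a seminorm, and (\ref{sign}) is imposed only on the whole drift. So one can
add to a Morrey drift a field of either of the following types.

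(a) $b_i=D_jF_{ij}$, where
$$\int_{Q_r(z)}|F-F_{B_r(x)}(t)|^2\,dydt\le K^2r^{n+2}$$
in all cylinders, and $F_{B_r(x)}(t)$ is the mean value over the ball. Here (\ref{B}) follows by integration by parts.
Thus the supremum over $t$ in the condition $F\in L_\infty(BMO)$ of \cite{SSSZ} can be replaced by a mean square.

(b) $\bb$ satisfies (\ref{KS}). Let $|w|\le1$ vanish outside $B_r$, and let $\chi$ be a cut-off function in $B_{2r}$
that equals $1$ in $B_r$. Since $4w=(\chi+w)^2-(\chi-w)^2$, we have
$|\int b_iw\,dx|\le C\delta(r^{n-1}+r^{n/2}\|Dw\|_2)+Cg(t)r^n$. Integration in $t$ gives (\ref{B}).\medskip

{\bf Remark 2}. Let ${\bf v}\in{\cal C}_0^\infty(\R^n)$ be a nonzero divergence-free field, and let $A>1$. Let
$\lambda_A(t)$ have period $A^{-2}$, be equal to $A$ on the fraction $A^{-1}$ of each period, and vanish elsewhere.
Considering $r\le A^{-1}$ and $r>A^{-1}$ separately, one sees that the drifts $\lambda_A(t){\bf v}(x)$ are bounded in
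$\mathbb M^{n+1}_{1,1}(\R^{n+1})$ uniformly in $A$. They are unbounded in $L_\infty(BMO^{-1})$ and in every Morrey
space with $\ell>1$, hence in all those of \cite{NU}. Nor do they satisfy (\ref{KS}) with fixed $\delta$ and $c$: to
see this, fix $\psi$ and integrate over $\{0<t<A:\ \lambda_A(t)=A\}$.

\section{Elliptic case}

For $\bb=\bb(x)$ denote by $\|\bb\|_{*,\Omega}$ the least $K$ such that
$$\Big|\int\bb\cdot\ww\,dx\Big|\le Kr^{\frac n2}\|D\ww\|_2,\qquad
\ww\in{\cal C}_0^\infty(B_r(x)),\quad B_r(x)\subset\Omega.$$
By the Cauchy inequality in $t$, we have $[\bb]_{\Omega\times\R}\le\|\bb\|_{*,\Omega}$.

For $\Omega=\R^n$ we write $\|\bb\|_*$. This is an equivalent norm in $BMO^{-1}$, the space of fields
$b_i=D_jF_{ij}$ with $F\in BMO$, cf.\ \cite{MV}. Let us recall why. The bound $\|\bb\|_*\le C\|F\|_{BMO}$ follows from
the John--Nirenberg inequality. Conversely, let $G$ be the fundamental solution of $\Delta$, let $h\in L_2(B_r)$ have
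zero mean, and put $\phi=DG*h$. Then $r^{-1}\|\phi\|_{2,B_{4r}}+\|D\phi\|_2\le C\|h\|_2$, and
$|x|^{-1}|\phi|+|D\phi|\le Cr^{\frac n2+1}|x|^{-n-1}\|h\|_2$ for $|x|>2r$. A partition of unity on dyadic annuli gives
$|\int b_i\phi|\le C\|\bb\|_*r^{n/2}\|h\|_2$. This means that $F_{ij}=D_jG*b_i$, defined modulo constants, belongs to
$BMO$.\medskip

{\bf Theorem 3.1} (the Harnack inequality). {\it Let $\cal L$ be an operator of the form (\,{\bf DE}) in $B_{2R}$
satisfying (\ref{ell}) and (\ref{sign}). Let $\bb=\bb^{(1)}+\bb^{(2)}$, where}
$$\|\bb^{(1)}\|_{\mathbb M_1^{n-1}(B_{2R})}+\|\bb^{(2)}\|_{*,B_{2R}}\le K.$$
{\it Then any nonnegative Lipschitz solution of ${\cal L}u=0$ in $B_{2R}$ satisfies
$\sup_{B_R}u\le N(n,\nu,K)\inf_{B_R}u$.}

\begin{proof} We have $[\bb]_{Q_{2R}}\le K$, and $u$ is a time-independent solution of ({\bf DP}).
\end{proof}

This extends the range $\frac n2<q\le n$ of \cite[Theorem 2.5]{NU} to $1\le q\le n$. For $\dv\bb=0$ the result is
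essentially contained in \cite{SSSZ}. In contrast to \cite{KV}, the negative part of $\dv\bb$ need not be
form-bounded.\medskip

{\bf Corollary 3.1} (one-sided Liouville theorem). {\it If the assumptions of Theorem 3.1 hold in $\R^n$, then
every locally Lipschitz solution of ${\cal L}u=0$ in $\R^n$ that is bounded from below is constant.}

\begin{proof} Apply Theorem 3.1 to $u-\inf u$ and let $R\to\infty$.
\end{proof}

{\bf Remark 3}. Condition (\ref{sign}) cannot be dropped. The function $\arctan x_1$ solves
$-\Delta u+b_iD_iu=0$ with $\bb=-D\ln(1+x_1^2)\in BMO^{-1}$. This example is due to J.~Spruck, see \cite{SSSZ}.

\section{The fundamental solution and the converse theorem}

In this section the coefficients are given in all of $\R^{n+1}$ and $\bb$ is bounded. The boundedness serves only to
justify computations. By \cite{Ar}, the equation has a continuous fundamental solution $\Gamma(x,t;y,s)\ge0$. It has
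the reproducing property, satisfies $\int\Gamma\,dy=1$, and has Gaussian decay with constants depending on
$\sup|\bb|$.

Let $f\ge0$ be bounded with compact support, and put $u(x;t)=\int\Gamma(x,t;y,s)f(y)\,dy$. Testing the equation with
cut-off functions that tend to $1$, we obtain
\begin{equation}\label{mass}
\int u(x;t)\,dx+\int_{\R^n\times]s,t[}u\,d(-\dv\bb)=\int f\,dx,
\end{equation}
where $-\dv\bb$ is a nonnegative measure. So the solution operators and their adjoints are contractions in $L_1$ and
in $L_\infty$. By (\ref{sign}), for both of them $\|u\|_2^2$ decreases at a rate of at least $2\nu\|Du\|_2^2$. Hence
Nash's argument \cite{Na} applies and gives
\begin{equation}\label{Nash}
\Gamma(x,t;y,s)\le C_*(n,\nu)\,(t-s)^{-\frac n2}.
\end{equation}

Consider the following properties, each with constants independent of the points and the scale.
\begin{itemize}
\item[(H)] Inequality (\ref{Harnack}) holds for nonnegative weak solutions in every cylinder.
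\item[(O)] Inequality (\ref{Holder}) holds for bounded weak solutions in every cylinder.
\item[(G)] $\Gamma(x,t;y,s)\le N(t-s)^{-\frac n2}\exp\big(-\frac{|x-y|^2}{N(t-s)}\big)$.
\item[(M)] $\int|x-y|^2\,\Gamma(x,t;y,s)\,dy\le N(t-s)$.
\end{itemize}

{\bf Lemma 4.1}. {\it We have {\rm(H)}$\Rightarrow${\rm(O)}$\Rightarrow${\rm(G)}$\Leftrightarrow${\rm(M)}. The
constants in each conclusion depend only on $n$, $\nu$ and the constants in the hypothesis.}

\begin{proof} The implication (H)$\Rightarrow$(O) is the proof of Corollary 2.2, and (G)$\Rightarrow$(M) is obvious.
We first show that either of (O), (M) implies the following statement for large $\lambda$:

(S) {\it if $v$ is a solution in $B_{\lambda\sqrt\tau}(x^0)\times\,]s,s+\tau[$, continuous in the closure, with
$0\le v\le1$ and $v(\cdot;s)=0$, then $v(x^0;t)\le\frac12$ for $s\le t\le s+\tau$.}

Under (O), we extend $v$ by zero to $t<s$ and get $v(x^0;t)\le N_2(2/\lambda)^\gamma$. Under (M), we put
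$r=\frac12\lambda\sqrt\tau$ and $W(x;t)=\int_{|y-x^0|>r}\Gamma(x,t;y,s)\,dy$. If $\lambda^2\ge16N$, the Chebyshev
inequality gives $W(x^0;t)\le\frac14$, and $W(x;t)\ge\frac34$ for $|x-x^0|=2r$. By the maximum principle
$v\le\frac43W$, and (S) follows.

Now we derive (G) from (S). Let $u$ be as in (\ref{mass}), with $\int f=1$. Put
$$\omega(\tau,d)=\sup\{u(x;t):\ \dist(x,{\rm supp}\,f)>d,\ \ s<t\le s+\tau\}.$$
By (S), $\omega(\tau,d+\lambda\sqrt\tau)\le\frac12\omega(\tau,d)$. Let $A=2(n+1)\lambda$. Using this inequality
$n+1$ times and then (\ref{Nash}), we find
$$\omega(\tau,A\sqrt\tau)\le2^{-n-1}\max\big\{\omega\big(\tfrac\tau4,\tfrac A2\sqrt\tau\big),\
C_*\big(\tfrac\tau4\big)^{-\frac n2}\big\}.$$
Thus $g(\tau)=\tau^{n/2}\omega(\tau,A\sqrt\tau)$ satisfies $g(\tau)\le\frac12\max\{g(\frac\tau4),C_*\}$. Since
$g(\tau)\le\tau^{n/2}\sup f\to0$ as $\tau\to0$, we get $g\le C_*$. Therefore
$\omega(\tau,(A+j\lambda)\sqrt\tau)\le2^{-j}C_*\tau^{-n/2}$ for all $j\ge0$. Letting $f$ concentrate at $y$, we obtain
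$$\Gamma(x,t;y,s)\le CT^{-\frac n2}\exp\big(-c|x-y|/\sqrt T\big),\qquad T=t-s.$$

Finally, we split $[s,t]$ into $m$ equal parts and apply this bound to each of them. The reproducing property and the
triangle inequality give
$$\exp\big(\tfrac c2|x-y|\sqrt{m/T}\,\big)\,\Gamma(x,t;y,s)\le C^m(T/m)^{-\frac n2}\le e^{C'm}T^{-\frac n2}.$$
Taking $m=1+\lfloor\delta|x-y|^2/T\rfloor$ with a small $\delta$, we arrive at (G).
\end{proof}

{\bf Theorem 4.2} (Gaussian bounds). {\it If $[\bb]_{\R^{n+1}}\le K$, then {\rm(G)} holds with $N=N(n,\nu,K)$. If in
addition $\dv\bb=0$, then also}
$$\Gamma(x,t;y,s)\ge N^{-1}(t-s)^{-\frac n2}\exp\Big(-\frac{N|x-y|^2}{t-s}\Big).$$

\begin{proof} The upper bound follows from Theorem 2.6 and Lemma 4.1. If $\dv\bb=0$, then $\int\Gamma\,dx=1$ by
(\ref{mass}). Put $T=t-s$. By (G), there is $x'$ with $|x'-y|\le C\sqrt T$ and
$\Gamma(x',s+\frac T2;y,s)\ge cT^{-n/2}$. We join $(x';s+\frac T2)$ to $(x;t)$ in $m=2+\lfloor4|x-x'|^2/T\rfloor$
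equal steps, and apply (\ref{Harnack}) with $R^2=\frac T{4m}$ at each step.
\end{proof}

In particular, the lower bound holds for divergence-free drifts in the whole class (\ref{KS}).\medskip

From now on $a_{ij}$ and $\bb$ {\it do not depend on $t$}. In Lemmas 4.3--4.5 we assume (G), and $C$ depends only on
$n$, $\nu$ and the constant in (G). We write $(\cdot,\cdot)$ for the scalar product in $L_2(\R^n)$. Let $P_t$ be the
semigroup with kernel $\Gamma(x,t;y,0)$. It corresponds to the form
$${\cal B}(f,g)=\int(a_{ij}D_jfD_ig+b_iD_if\,g)\,dx,\qquad f,g\in W^1_2(\R^n).$$
Let $T_t$ be {\it either} $P_t$ {\it or} its adjoint $P_t^*$, with kernel $T_t(x,y)$ and generator $-\cal A$. In both
cases the kernel satisfies (G), $T_t$ is a contraction in $L_2$ and in $L_\infty$, and
$({\cal A}f,f)\ge\nu\|Df\|_2^2$ on the domain of $\cal A$. Put $\kappa_t=1-T_t1$, so that $0\le\kappa_t\le1$. For
$T_t=P_t$ we have $\kappa_t=0$.\medskip

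{\bf Lemma 4.3}. {\it For every ball $B$ of radius $r$ and every $t\le r^2$ we have
$\int_B\kappa_t\,dx\le Ctr^{n-2}$.}

\begin{proof} Let $T_t=P_t^*$ and $B=B_r$. Denote by $\mathfrak m$ the measure $-\dv\bb$ on $\R^n$. Let $f$ be the
indicator of $B_{\lambda r}$. If $\lambda$ is large, then (G) and $P_s1=1$ give $P_sf\ge\frac12$ in $B_r$ for
$s\le r^2$. So (\ref{mass}) implies $\mathfrak m(B_r)\le Cr^{n-2}$, and the same holds for every ball. Now let $f$ be
the indicator of $B_r$. By (\ref{mass}) and (G),
$$\int_{B_r}\kappa_t\,dx=\int_0^t\!\!\int P_sf\,d\mathfrak m\,ds\le Ct\int e^{-|x|/r}d\mathfrak m\le Ctr^{n-2}.
\qedhere$$
\end{proof}

Below, $\rho$ runs over $1,\frac12,\frac14,\dots$, and $E_\rho$ denotes averaging over dyadic cubes of side $\rho$.
Fix an even nonnegative $\phi\in{\cal C}_0^\infty(B_1)$ with integral $1$, and put
$\phi_\rho(x)=\rho^{-n}\phi(x/\rho)$. We need two standard facts, see \cite{JSW} and \cite{AHLMT}.\medskip

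{\bf Proposition A}. {\it Let $g\in L_2(\R^n)$.

1. $\sum_\rho\|E_\rho g-\phi_\rho*\phi_\rho*g\|_2^2\le C(n)\|g\|_2^2$.

2. (Carleson embedding.) Suppose that $\sum_{\rho\le r}\int_I|\gamma_\rho|^2\le K|I|$ for every dyadic cube $I$ of
side $r\le1$. Then $\sum_\rho\|\gamma_\rho E_\rho g\|_2^2\le C(n)K\|g\|_2^2$.}\medskip

We put
$$\Theta_\rho f=\rho^{-1}(f-T_{\rho^2}f),\qquad\gamma_\rho(x)=\rho^{-1}\int T_{\rho^2}(x,y)(y-x)\,dy.$$
By (G), $|\gamma_\rho|\le C$.\medskip

{\bf Lemma 4.4}. {\it For $f\in W^1_2(\R^n)$ we have}
$$\Theta_\rho f=\rho^{-1}\kappa_{\rho^2}f-\gamma_\rho\cdot E_\rho Df+{\cal R}_\rho f,\qquad
\sum_\rho\|{\cal R}_\rho f\|_2^2\le C\|Df\|_2^2.$$

\begin{proof} Put $f_\rho=\phi_\rho*\phi_\rho*f$. A direct computation gives
\begin{multline*}
{\cal R}_\rho f=\rho^{-1}(1-\kappa_{\rho^2}-T_{\rho^2})(f-f_\rho)+\gamma_\rho\cdot(E_\rho Df-Df_\rho)\\
-\rho^{-1}\int T_{\rho^2}(x,y)\big[f_\rho(y)-f_\rho(x)-Df_\rho(x)\cdot(y-x)\big]\,dy.
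\end{multline*}
The norm of the first term is at most $2\rho^{-1}\|f-f_\rho\|_2$. The second term is handled by Proposition A,
part 1. Let $M$ be the Hardy--Littlewood maximal operator. By Taylor's formula, the expression in square brackets is
bounded by
$$C|y-x|^2\big(1+|y-x|/\rho\big)^n\,M\big(D^2(\phi_\rho*f)\big)(x).$$
So, by (G), the norm of the third term is at most $C\rho\|D^2(\phi_\rho*f)\|_2$. It remains to note that
$$\sum_\rho\big(\rho^{-2}\|f-f_\rho\|_2^2+\rho^2\|D^2(\phi_\rho*f)\|_2^2\big)\le C\|Df\|_2^2$$
by the Plancherel theorem.
\end{proof}

The cones and the stopping time in the next proof come from \cite{HLM} and \cite{AHLMT}.\medskip

{\bf Lemma 4.5}. {\it For $f\in W^1_2(\R^n)$ we have}
$$\sum_\rho\|\Theta_\rho f-\rho^{-1}\kappa_{\rho^2}f\|_2^2\le C\|Df\|_2^2.$$

\begin{proof} By Lemma 4.4, it suffices to verify the hypothesis of Proposition A, part 2. Fix a unit vector $\bf e$
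and a dyadic cube $I$ of side at most $1$. Since (\ref{ell}), (\ref{sign}) and (G) are invariant under translation and
scaling, we may assume in steps 1 and 2 that $I=[0,1[^n$.

{\bf 1}. Put $h=\chi(x)\,x\cdot{\bf e}$, where $\chi\in{\cal C}_0^\infty$ is a fixed function equal to $1$ near
$\overline I$. We have
$$h-T_sh=\kappa_sh-\int T_s(x,y)\big(h(y)-h(x)\big)\,dy.$$
So Lemma 4.3, the bound $\kappa_s^2\le\kappa_s$ and (G) give $\|h-T_sh\|_2\le C\sqrt s$ for $s\le1$. For $\tau\le1$
set $f=\tau^{-1}\int_0^\tau T_sh\,ds$. Then ${\cal A}f=\tau^{-1}(h-T_\tau h)$, and
$$\|f\|_\infty\le C,\qquad\|f-h\|_2\le C\tau^{\frac12},\qquad\|{\cal A}f\|_2\le C\tau^{-\frac12},$$
$$\nu\|Df\|_2^2\le({\cal A}f,f)\le C\tau^{-\frac12}.$$
By the divergence theorem and the multiplicative trace inequality,
$$\Big|\int_ID(f-h)\,dx\Big|\le C\|f-h\|_2^{\frac12}\|f-h\|_{W^1_2}^{\frac12}\le C\tau^{\frac18}.$$
We fix $\tau$ so that the right-hand side is at most $\frac14$. Since $Dh={\bf e}$ in $I$ and
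$\|\Theta_\rho f\|_2\le\rho\|{\cal A}f\|_2$, we obtain
\begin{equation}\label{test}
\int_I{\bf e}\cdot Df\,dx\ge\tfrac34,\qquad\|Df\|_2\le C_1,\qquad\sum_\rho\|\Theta_\rho f\|_2^2\le C.
\end{equation}
Here $C_1\ge1$ does not depend on $I$ and $\bf e$.

{\bf 2}. Put $\Lambda=8C_1^3$ and $\eta=(8C_1^2)^{-1}$. Consider the maximal dyadic cubes $J\subset I$ for which
$$\int_J{\bf e}\cdot Df\,dx\le\tfrac14|J|\qquad\mbox{or}\qquad\int_J|Df|\,dx\ge\Lambda|J|.$$
Let $U_1$ be the union of those that satisfy the first inequality, and let $U_2$ be the union of the others. Then
$|U_2|\le C_1/\Lambda=\eta$. By (\ref{test}), $\frac34\le\frac14+C_1|I\setminus U_1|^{1/2}$, that is,
$|I\setminus U_1|\ge2\eta$. Hence
\begin{equation}\label{pack}
\sum|J|\le(1-\eta)|I|.
\end{equation}

Put $\gamma_\rho^{\bf e}(x)=\gamma_\rho(x)$ if $\gamma_\rho(x)\ne0$ and
$\big|\gamma_\rho(x)/|\gamma_\rho(x)|-{\bf e}\big|\le(8\Lambda)^{-1}$, and $\gamma_\rho^{\bf e}(x)=0$ otherwise. Call
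a pair $(x,\rho)$, $x\in I$, {\it good} if the dyadic cube of side $\rho$ containing $x$ lies in none of the cubes
$J$. For such pairs ${\bf e}\cdot E_\rho Df>\frac14$ and $|E_\rho Df|<\Lambda$. So, by Lemma 4.4,
$$|\gamma_\rho^{\bf e}|\le8|\gamma_\rho\cdot E_\rho Df|
\le C\big(|\Theta_\rho f|+|{\cal R}_\rho f|+\rho^{-1}\kappa_{\rho^2}\big).$$
We multiply by $|\gamma_\rho^{\bf e}|$, and use the Cauchy inequality in the first two terms and the bound
$|\gamma_\rho^{\bf e}|\le C$ in the third. This gives
$$|\gamma_\rho^{\bf e}|^2\le C\big(|\Theta_\rho f|^2+|{\cal R}_\rho f|^2+\rho^{-1}\kappa_{\rho^2}\big).$$
By Lemma 4.3, $\sum_\rho\rho^{-1}\int_I\kappa_{\rho^2}\le C\sum_\rho\rho$. Together with (\ref{test}) and Lemma 4.4,
this shows that the good pairs contribute at most $C|I|$ to $\sum_\rho\int_I|\gamma_\rho^{\bf e}|^2$.

{\bf 3}. For $\ep>0$ let $K_\ep$ be the supremum of $|I|^{-1}\sum_{\ep\le\rho\le r}\int_I|\gamma_\rho^{\bf e}|^2$ over
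all dyadic cubes $I$ of side $r\le1$. It is finite. By (\ref{pack}), the pairs that are not good contribute at most
$K_\ep(1-\eta)|I|$. So $K_\ep\le C+(1-\eta)K_\ep$, and $K_\ep\le C/\eta$. We let $\ep\to0$ and sum over a finite
$(8\Lambda)^{-1}$-net of unit vectors $\bf e$.
\end{proof}

{\bf Theorem 4.6} (the converse theorem). {\it Let $a_{ij}$ and $\bb$ be bounded, time-independent coefficients in
$\R^n$ satisfying (\ref{ell}) and (\ref{sign}). Then each of the properties {\rm(H)}, {\rm(O)}, {\rm(G)}, {\rm(M)} is
equivalent to $\bb\in BMO^{-1}$. The norm $\|\bb\|_*$ and the constants in any one of these properties control each
other, with bounds that depend in addition only on $n$ and $\nu$.}

\begin{proof} If $\|\bb\|_*<\infty$, then (H) holds by Theorem 2.6. In view of Lemma 4.1, it remains to bound
$\|\bb\|_*$ under the assumption (G). By translation and scaling, it suffices to prove that
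\begin{equation}\label{goal}
\Big|\int b_ig\,dx\Big|\le C\|Dg\|_2,\qquad g\in{\cal C}_0^\infty(B_1),\quad i=1,\dots,n.
\end{equation}
Fix $f\in{\cal C}_0^\infty(B_2)$ equal to $x_i$ in $B_1$. Then ${\cal B}(f,g)=\int b_ig+\int a_{ji}D_jg$, so we have to
estimate ${\cal B}(f,g)$.

As $t\to0$, the averages $t^{-1}\int_0^tP_sf\,ds$ tend to $f$ weakly in $W^1_2$, by the energy estimate for $P_sf-f$.
Hence ${\cal B}(f,g)=\lim_{t\to0}t^{-1}(f-P_tf,g)$. The semigroup property gives
$$\frac{1-P_t}t-\frac{1-P_{4t}}{4t}=\frac{3+2P_t+P_{2t}}4\cdot\frac{(1-P_t)^2}t.$$
Let $\Theta_\rho$ correspond to $T_t=P_t$. Its adjoint $\Theta_\rho^*$ corresponds to $T_t=P_t^*$. Summing the last
identity over $t=\rho^2$, $\rho\le\frac12$, we obtain
$${\cal B}(f,g)=(f-P_1f,g)+\sum_{\rho\le1/2}(F_\rho,\Theta_\rho^*g),\qquad
F_\rho=\tfrac14(3+2P_{\rho^2}+P_{2\rho^2})\Theta_\rho f.$$
The first term is bounded by $C\|g\|_2\le C\|Dg\|_2$. Since $P_t1=1$, Lemma 4.5 gives
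$\sum_\rho\|F_\rho\|_2^2\le C$, and (G) gives $\|F_\rho\|_\infty\le C$. Now we apply Lemma 4.5 to $P_t^*$. With
$\kappa_t=1-P_t^*1$, it yields
$$\sum_\rho|(F_\rho,\Theta_\rho^*g)|\le C\|Dg\|_2+C\sum_\rho\rho^{-1}\int\kappa_{\rho^2}|g|\,dx.$$
Let $p=\frac{2n}{n+1}$. Since $\kappa_t\le1$, Lemma 4.3 gives
$\|\kappa_{\rho^2}\|_{p,B_1}\le C\rho^{2/p}=C\rho^{1+\frac1n}$. The conjugate exponent is $p'=\frac{2n}{n-1}$, and
$\|g\|_{p'}\le C\|Dg\|_2$ by the Sobolev inequality. So the last sum is at most $C\|Dg\|_2\sum_\rho\rho^{1/n}$, and
(\ref{goal}) follows.
\end{proof}

{\bf Remark 4}. Since the bounds do not involve $\sup|\bb|$, the theorem extends to singular drifts. Let $\bb(x)$
satisfy (\ref{sign}), and let its mollifications $\bb^\ep$ be bounded; for instance, $\bb$ may be uniformly locally
integrable. Then $\dv\bb^\ep\le0$ and $\|\bb\|_*=\sup_\ep\|\bb^\ep\|_*$. Hence $\bb\in BMO^{-1}$ if and only if the
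equations with drifts $\bb^\ep$ have property (H) with a common constant.\medskip

{\bf Remark 5}. Time independence is essential in Theorem 4.6. Let $a_{ij}=\delta_{ij}$ and
$\bb=g'(t){\bf e}$, where $|{\bf e}|=1$ and $g(t)=\omega^{-1}\sin(\omega^2t)$. The function $u(x+g(t){\bf e};t)$ solves
the heat equation, and $|g(t)-g(s)|\le\sqrt{2|t-s|}$. A chain of Harnack inequalities for the heat equation therefore
gives (H) with a constant independent of $\omega$. However, $[\bb]_{Q_1}\ge c\,\omega$ for large $\omega$.

\begin{thebibliography}{AHLMT}

\bibitem[AD]{AD}
D. Albritton, H. Dong, {\em Regularity properties of passive scalars with rough divergence-free drifts},
arXiv:2107.12511.

\bibitem[Ar]{Ar}
D.G. Aronson, {\em Non-negative solutions of linear parabolic equations}, Ann. Scuola Norm. Sup. Pisa {\bf22} (1968),
607--694.

\bibitem[AHLMT]{AHLMT}
P. Auscher, S. Hofmann, M. Lacey, A. McIntosh, Ph. Tchamitchian, {\em The solution of the Kato square root problem for
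second order elliptic operators on $\R^n$}, Ann. of Math. {\bf156} (2002), 633--654.

\bibitem[CV]{CV}
L. Caffarelli, A. Vasseur, {\em Drift diffusion equations with fractional diffusion and the quasi-geostrophic
equation}, Ann. of Math. {\bf171} (2010), 1903--1930.

\bibitem[DG]{DG}
E. De Giorgi, {\em Sulla differenziabilit\`a e l'analiticit\`a delle estremali degli integrali multipli regolari},
Mem. Accad. Sci. Torino {\bf3} (1957), 25--43.

\bibitem[EH]{EH}
L. Escauriaza, S. Hofmann, {\em Kato square root problem with unbounded leading coefficients}, Proc. Amer. Math. Soc.
{\bf146} (2018), 5295--5310.

\bibitem[FV]{FV}
S. Friedlander, V. Vicol, {\em Global well-posedness for an advection-diffusion equation arising in
magneto-geostrophic dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf28} (2011), 283--301.

\bibitem[HP]{HP}
R. Harvey, J. Polking, {\em Removable singularities of solutions of linear partial differential equations}, Acta Math.
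{\bf125} (1970), 39--56.

\bibitem[HLM]{HLM}
S. Hofmann, M. Lacey, A. McIntosh, {\em The solution of the Kato problem for divergence form elliptic operators with
Gaussian heat kernel bounds}, Ann. of Math. {\bf156} (2002), 623--631.

\bibitem[JSW]{JSW}
R.L. Jones, A. Seeger, J. Wright, {\em Strong variational and jump inequalities in harmonic analysis}, Trans. Amer.
Math. Soc. {\bf360} (2008), 6711--6742.

\bibitem[KS]{KS}
D. Kinzebulatov, Yu.A. Sem\"enov, {\em Regularity for parabolic equations with singular non-zero divergence vector
fields}, arXiv:2205.05169.

\bibitem[KV]{KV}
D. Kinzebulatov, R. Vafadar, {\em On divergence-free (form-bounded type) drifts}, arXiv:2209.04537.

\bibitem[LSU]{LSU}
O.A. Ladyzhenskaya, V.A. Solonnikov, N.N. Ural'tseva, {\em Linear and quasi-linear equations of parabolic type},
Transl. Math. Monographs {\bf23}, AMS, 1968.

\bibitem[MV]{MV}
V.G. Maz'ya, I.E. Verbitsky, {\em Form boundedness of the general second order differential operator}, Comm. Pure
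Appl. Math. {\bf59} (2006), 1286--1329.

\bibitem[MZ]{MZ}
N.G. Meyers, W.P. Ziemer, {\em Integral inequalities of Poincar\'e and Wirtinger type for BV functions}, Amer. J. Math.
{\bf99} (1977), 1345--1360.

\bibitem[Mo]{Mo}
J. Moser, {\em A Harnack inequality for parabolic differential equations}, Comm. Pure Appl. Math. {\bf17} (1964),
101--134.

\bibitem[Na]{Na}
J. Nash, {\em Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math. {\bf80} (1958), 931--954.

\bibitem[NU]{NU}
A.I. Nazarov, N.N. Ural'tseva, {\em The Harnack inequality and related properties for solutions to elliptic and
parabolic equations with divergence-free lower-order coefficients}, St. Petersburg Math. J. {\bf23} (2012), 93--115.
Theorem numbers refer to the arXiv version of November 2010.

\bibitem[Os]{Os}
H. Osada, {\em Diffusion processes with generators of generalized divergence form}, J. Math. Kyoto Univ. {\bf27}
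(1987), 597--619.

\bibitem[QX]{QX}
Z. Qian, G. Xi, {\em Parabolic equations with singular divergence-free drift vector fields}, arXiv:1612.07727.

\bibitem[Sa]{Sa}
M.V. Safonov, {\em Mean value theorems and Harnack inequalities for second-order parabolic equations}, Nonlinear
problems in mathematical physics and related topics, II, Kluwer/Plenum, 2002, 329--352.

\bibitem[Se]{Se}
Yu.A. Sem\"enov, {\em Regularity theorems for parabolic equations}, J. Funct. Anal. {\bf231} (2006), 375--417.

\bibitem[SSSZ]{SSSZ}
G. Seregin, L. Silvestre, V. \v Sver\'ak, A. Zlato\v s, {\em On divergence-free drifts}, J. Differential Equations
{\bf252} (2012), 505--540.

\end{thebibliography}
\end{document}
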